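\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{subsection}

\begin{document}

\title[Families without symplectic monodromy at infinity]{Families of
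  canonically polarized varieties\\ without symplectic monodromy at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $f\colon X\to U$ be a smooth family of canonically polarized complex
manifolds over a smooth quasi-projective variety, and let $Y$ be a smooth
projective compactification of $U$. Viehweg's hyperbolicity conjecture, proved
by Campana and P\u aun \cite{CP19} on the basis of \cite{VZ02}, asserts that $U$
is of log general type if the variation $\Var(f)$ is maximal. Assuming the
minimal model program, Kebekus and Kov\'acs \cite{KK08} had bounded the
variation by the Kodaira dimension of the base when $U=Y$, and Taji \cite{Taj16}
established the logarithmic bound in general. These theorems count every
boundary component in full. They do not constrain $Y$ itself, nor the
fundamental group of $U$, which L\"u, Sun and Zuo \cite{LSZ21} expect to be
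large. This paper shows that the theorem for compact bases remains true for $Y$,
whatever the degenerate fibres look like, as soon as the symplectic monodromy
around the boundary is trivial. That condition is automatic if $U$ is simply
connected.

The statement involves one definition and, in its last part only, one standard
conjecture.

\begin{defn}
  Choose a Hermitian metric on $\omega_{X/U}$ whose curvature form $\Theta$ is
  positive on the fibres. The $\Theta$-orthogonal complements of the fibres form
  a connection. Its holonomy is symplectic, and Hamiltonian along contractible
  loops. It therefore defines the \emph{symplectic monodromy}
  $\pi_1(U,u)\to\Symp(X_u)/\Ham(X_u)$. The kernel does not depend on the metric,
  because any two choices can be interpolated. We call $f$ \emph{symplectically
  unramified} if the symplectic monodromy factors through $\pi_1(Y)$.
\end{defn}

\begin{conjecture}[Good minimal models for $\kappa=0$]\label{conj}
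  Every smooth projective variety of Kodaira dimension zero is birational to a
  $\Q$-factorial terminal variety whose canonical divisor is $\Q$-linearly
  trivial.
\end{conjecture}

\begin{rem}
  Conjecture~\ref{conj} holds in dimension at most three. A proof in all
  dimensions is announced in \cite{Ab26}.
\end{rem}

Our main result puts no restriction on the dimension of the base or of the
fibres.

\begin{thm}\label{thm:main}
  Assume that $f$ is symplectically unramified, and let $A$ be an ample divisor
  on $Y$.
  \begin{enumerate}
  \item If $\Var(f)=\dim Y$, then $Y$ is of general type.
  \item If $K_Y$ is pseudoeffective, then there is a constant $c>0$ such that
    \[
      \vol(K_Y+tA)\geq c\,t^{\dim Y-\Var(f)}\qquad\text{for all }0<t\leq1.
    \]
  \item If $\kappa(Y)\geq0$ and Conjecture~\ref{conj} holds in dimension
    $\dim Y-\kappa(Y)$, then $\Var(f)\leq\kappa(Y)$.
  \end{enumerate}
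\end{thm}

\begin{cor}\label{cor:sc}
  Assume that $U$ is simply connected. If $f$ has maximal variation, then $Y$ is
  of general type. If $K_Y\equiv0$, then $f$ is isotrivial. \qed
\end{cor}

\begin{rem}
  If $f$ extends smoothly over the general point of each boundary divisor, then
  Theorem~\ref{thm:main}(1) is the theorem of \cite{CP19}. No such extension is
  assumed here, and our proof produces no Viehweg--Zuo sheaf. On the other hand,
  we do not prove the topological hyperbolicity proposed in \cite{LSZ21}.
  Corollary~\ref{cor:sc} leaves open the simply connected bases whose
  compactification is of general type. See Theorem~\ref{thm:finite} for
  subvarieties and finite fundamental groups.
\end{rem}

The proof plays two statements on holomorphic discs against each other.
Proposition~\ref{prop:A} bounds the area of a disc by the logarithmic length of
its boundary. It rests on Seidel's theorem that Hamiltonian fibrations over the
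sphere have holomorphic sections \cite{Sei97}. Floer theory was applied to
families over $\PP^1$ with few singular fibres by Pieloch \cite{Pie21}.
Proposition~\ref{prop:B} constructs large discs in varieties that are not of
general type. The idea of taking the second variation at an extremal disc comes
from OpenAI's proof of Kobayashi's ampleness conjecture \cite{OAI26}. The use of
Gauduchon metrics and Boucksom's volume formula in this context appears in the
work of Qin and Tian \cite{QT26}. Those papers concern hyperbolic spaces. Here
$Y$ may contain rational curves, and the essential additional point is that our
discs stay away, on average, from a prescribed divisor.

\section{Proof of Theorem~\ref*{thm:main}}\label{sec:proof}

\subsection{Setup}

Put $d=\dim Y$ and $v=\Var(f)$. We may assume that $v\geq1$. We are free to
shrink $U$ and to blow up $Y$. Indeed, $\pi_1(Y)$ is a birational invariant, and
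for a birational morphism $Y'\to Y$ and an ample divisor $A'$ on $Y'$, pushing
forward sections gives $\vol(K_{Y'}+tA')\leq\vol(K_Y+CtA)$. The letter $C$
denotes positive constants that may change from line to line, and $\Delta$ is
the unit disc.

Let $Z$ be a projective variety whose function field is the algebraic closure in
$\C(Y)$ of the function field of the image of the moduli map. Thus $\dim Z=v$.
We may assume that $\pi\colon Y\to Z$ is a morphism. Fix a very ample line bundle
$H$ on $Z$, with Fubini--Study form $\omega_Z$.

\begin{claim}\label{claim:setup}
  After shrinking $U$, there are a smooth open set $Z^\circ\subset Z$, a finite
  \'etale cover $Z'\to Z^\circ$ and a smooth family $X'\to Z'$ with the following
  properties.
  \begin{enumerate}
  \item The map $U\to Z^\circ$ is a $C^\infty$ fibre bundle. The families $X$ and
    $X'$ become isomorphic on a finite \'etale cover of $U$ that maps to $Z'$ over
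    $Z^\circ$.
  \item The family $X'$ extends to a stable family $\overline X'\to\overline Z'$
    over a smooth projective variety that maps to $Z$. For some $m,k>0$ there are
    sections $q_0,\dots,q_M$ of
    $\omega^{[m]}_{\overline X'/\overline Z'}\otimes H^{-k}$ that embed every
    fibre of $X'$. The metric which they induce on $\omega_{X'/Z'}$ is preserved
    by all isomorphisms between fibres above the same point of $Z^\circ$. Its
    curvature is the K\"ahler form
    $\Theta=\frac1m(q^*\omega_{\mathrm{FS}}+k\omega_Z)$.
  \item There are units $\phi'_i$ on $Z'$ such that all $\Theta$-horizontal lifts
    $\xi^\#$ of a tangent vector $\xi$ of $Z'$ satisfy
    $|\xi^\#|_\Theta\leq C\sum_i|d\log\phi'_i(\xi)|$.
  \end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:setup}]
  The fibres have finite automorphism groups, and the moduli of stable varieties
  is proper \cite{Kol23}. Hence some generically finite Galois cover
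  $\overline Z'\to Z$ carries a stable family of maximal variation that induces
  the moduli map. We can arrange that a finite group $G$ acts on
  $\overline X'\to\overline Z'$ and induces all isomorphisms between fibres above
  a general point of $Z$. For a stable family of maximal variation with klt
  general fibre, $f_*\omega^{[r]}$ is big for sufficiently divisible $r$
  \cite[Thm.~1.3]{KP17}. So there are sections $q_i$ of some
  $\omega^{[m]}\otimes H^{-1}$ that embed the general fibre. Replacing them by all
  products $\prod_{\gamma\in G}\gamma^*q_{i_\gamma}$ gives (2).

  For (3), let $X_1\to Z_1$ be a toroidal morphism of smooth projective
  varieties, birational to $\overline X'\to\overline Z'$, such that $Z_1$ maps to
  $Z$ and $q$ is a morphism on $X_1$ \cite[Thm.~2.1]{AK00}. It is surjective on
  logarithmic tangent bundles. So at a general point of the fibre, $\xi$ has a
  lift whose $\Theta$-norm is at most $C$ times the logarithmic norm of $\xi$. The
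  horizontal lift is the shortest lift, so it obeys the same bound, at all points
  of the fibre by continuity. The logarithmic norm is dominated by
  $\sum|d\log\phi'_i|$ for finitely many local coordinates $\phi'_i$ on $Z_1$.
  These become units after shrinking.

  Finally, (1) follows after further shrinking, from generic \'etaleness of the
  Isom scheme and from Ehresmann's theorem for normal crossing pairs.
\end{proof}

By (1) and (2), the metric and the form $\Theta$ descend to $X$.

\subsection{Two statements on discs}

Let $g$ be a holomorphic map from a neighbourhood of $\overline\Delta$ to $Z$,
with $g(\partial\Delta)\subset Z^\circ$. We call $g$ \emph{admissible} if there
are a finite set $S\subset\Delta$ and a smooth lift
$\overline\Delta\setminus S\to U$ of $g$ along which the symplectic monodromy is
trivial. Since $f$ is symplectically unramified, the projection of any disc in
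$Y$ with boundary in $U$ is admissible.

\begin{prop}\label{prop:A}
  There are nonzero rational functions $\phi_1,\dots,\phi_l$ on $Z$ and a
  constant $C$ such that every admissible disc satisfies
  \[
    \int_\Delta g^*\omega_Z\leq C\,L(g|_{\partial\Delta}),\qquad\text{where}\quad
    L(\gamma)=\sum_i\int_\gamma|d\log\phi_i|.
  \]
\end{prop}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and $M_r$ for the
mean over the circle $|z|=r$. For a disc $g$ and a $(1,1)$-form $\alpha$, put
\[
  T_\alpha(r)=T_\alpha(r;g)=\int_{|z|<r}\log\frac{r^2}{|z|^2}\;g^*\alpha .
\]
Jensen's formula reads $T_{dd^c\psi}(r)=M_r(\psi\circ g)-\psi(g(0))$.

\begin{prop}\label{prop:B}
  Let $Y$ be a smooth projective variety of dimension $d$ with $K_Y$
  pseudoeffective, and let $\pi\colon Y\to Z$ be a surjective morphism to a
  projective variety of dimension $v$. Assume that
  \begin{equation}\label{eq:small}
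    \liminf_{t\to0}\;t^{v-d}\vol(K_Y+tA)=0 .
  \end{equation}
  Let $s\neq0$ be a section of a Hermitian line bundle on $Y$ with $\|s\|\leq1$,
  and put $\lambda=-\log\|s\|^2$. Then there are a constant $C$ and holomorphic
  maps $g_j$ from neighbourhoods of $\overline\Delta$ to $Y$ with the following
  properties.
  \begin{enumerate}
  \item We have $\lambda(g_j(0))\leq C$ and
    $E_j:=\int_0^1T_{\pi^*\omega_Z}(r;g_j)\,2r\,dr\to\infty$.
  \item For all $0<x_1<x_2$, the mean of $\lambda\circ g_j$ over the flat cylinder
    $x_1\leq-\log|z|\leq x_2$ is at most
    $C\bigl(\log E_j+x_2+\log^+\frac1{x_2-x_1}\bigr)$.
  \end{enumerate}
\end{prop}

These are proved in Sections~\ref{sec:A} and~\ref{sec:B}. We now deduce
Theorem~\ref{thm:main} from them.

\subsection{The case where $\boldsymbol{K_Y}$ is not pseudoeffective}

\begin{claim}\label{claim:rational}
  Let $b\colon\PP^1\to Z$ be a morphism. If, outside a finite set, $b$ has a
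  smooth lift to $U$ with trivial symplectic monodromy, then $b$ is constant.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:rational}]
  Apply Proposition~\ref{prop:A} to the complement of a small disc around a point
  mapping into $Z^\circ$, and let the radius tend to zero. If no $\phi_i$ is
  identically zero or infinite on the curve, we can choose the point so that
  $L\to0$, and $b$ has area zero. In general, the proof in Section~\ref{sec:A}
  shows that $L$ may be replaced by the length for a Hermitian metric on
  $Z^\circ$, see Remark~\ref{rem:length}. This length also tends to zero.
\end{proof}

If $K_Y$ is not pseudoeffective, then $Y$ is uniruled \cite{BDPP13}. By
Claim~\ref{claim:rational}, $\pi$ contracts the rational curves through a general
point. Hence $v<d$.

\subsection{The case where $\boldsymbol{K_Y}$ is pseudoeffective}

Suppose that Theorem~\ref{thm:main}(2) fails, so that \eqref{eq:small} holds.
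Write $\phi_i=s_i/s_0$ with sections $s_i$ of a power of $H$, all of norm at most
one. Let $s$ be the product of the $\pi^*s_i$ and of a section of norm at most one
that vanishes on $Y\setminus U$. Take the discs $g_j$ of
Proposition~\ref{prop:B}. Their centres stay in a compact subset of $U$. We drop
the index $j$, and all constants below are independent of it.

Let $x=-\log|z|$. Write $T(x)$ for $T_{\pi^*\omega_Z}(e^{-x})$, and $a(x)$ for the
area of $\pi\circ g$ on $|z|<e^{-x}$. Thus $T'=-2a$. The function $x^{1/2}T(x)$
attains its maximum $E^*$ at some $x_0>0$. Then
\begin{equation}\label{eq:scale}
  E\leq CE^*,\qquad T(x)\leq(x_0/x)^{1/2}\,T(x_0),\qquad a(x_0)=T(x_0)/4x_0 .
\end{equation}
In particular, $E^*\to\infty$.

\begin{claim}\label{claim:scale}
  We have $x_0\to\infty$ and $T(x_0)\leq Cx_0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:scale}]
  Consider $w_i=\log|\phi_i\circ\pi\circ g|^2$ on the cylinder
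  $x_0/4\leq x\leq2x_0$. We have $|w_i|\leq\lambda\circ g$, so the mean of $|w_i|$
  is at most
  \[
    \bar\lambda=C\bigl(\log E^*+x_0+\log^+(1/x_0)\bigr).
  \]
  The measure $dd^cw_i$ counts zeros and poles. By Jensen's formula at $x=x_0/8$
  and by \eqref{eq:scale}, its total variation on the cylinder is at most
  $C(T(x_0)+1)/x_0$. On concentric discs $D_\varrho\subset D_{2\varrho}$ in the
  plane there is the scale invariant estimate
  \[
    \int_{D_\varrho}|\nabla w|\leq C\varrho^{-1}\int_{D_{2\varrho}}|w|
    +C\varrho\int_{D_{2\varrho}}|dd^cw| .
  \]
  Apply it on the universal cover of the cylinder, with $\varrho=\eps x_0$ and
  $\eps\leq1/8$, and average over the centres. Proposition~\ref{prop:A} applies to
  almost every circle $x=\mathrm{const}$. We obtain
  \[
    \frac{T(x_0)}8\leq\int_{x_0/2}^{x_0}a(x)\,dx
    \leq C\sum_i\int_{x_0/2\leq x\leq x_0}|\nabla w_i|
    \leq C\eps^{-1}\bar\lambda+C\eps\,(T(x_0)+1).
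  \]
  A small fixed $\eps$ gives $T(x_0)\leq C\bar\lambda$. If $x_0$ were bounded along
  a subsequence, multiplication by $x_0^{1/2}$ would give $E^*\leq C\log E^*$, which
  is impossible. So $x_0\to\infty$. Since
  $\log E^*=\log T(x_0)+\frac12\log x_0$, the second assertion follows.
\end{proof}

By \eqref{eq:scale} and Claim~\ref{claim:scale},
$a(x_0/2)\leq2T(x_0/4)/x_0\leq C$. So the maps $G_j(z)=\pi(g_j(e^{-x_0/2}z))$ have
bounded area on $\Delta$. If their derivatives were bounded on a fixed disc around
$0$ along a subsequence, we would get $T(x_0)=O(e^{-x_0})$, contradicting
$E^*\to\infty$. By Gromov compactness with a marked point, a subsequence therefore
develops a nonconstant tree of rational curves at $0$, which passes through
$\lim G_j(0)\in Z^\circ$. Let $b\colon\PP^1\to Z$ be a nonconstant component
through that point.

Outside a finite set, $b$ is a locally uniform limit of affine
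reparametrizations of $\pi\circ g_j$. Enlarge this set by
$b^{-1}(Z\setminus Z^\circ)$, and remove small discs around its points. On the
remaining compact surface, $b$ is homotopic in $Z^\circ$ to the reparametrized map
$\pi\circ g_j$ for large $j$. Off finitely many points, $g_j$ is a lift of the
latter to $U$ with trivial symplectic monodromy. As $U\to Z^\circ$ is a fibre
bundle, $b$ has such a lift too, and the lift extends over the punctured discs
that were removed. This contradicts Claim~\ref{claim:rational}, and proves
Theorem~\ref{thm:main}(2).

If $v=d$, then $K_Y$ is pseudoeffective by the previous case. Letting $t\to0$ in
(2) gives $\vol(K_Y)>0$, which proves (1).

\subsection{The case where $\boldsymbol{\kappa(Y)\geq0}$}

We may assume that the Iitaka fibration of $Y$ is a morphism. Its general fibre
$F$ has Kodaira dimension zero, and the restriction of $f$ to $F\cap U$ is
symplectically unramified. After blowing up $F$, Conjecture~\ref{conj} provides a
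birational morphism $p\colon F\to F_0$ with $p_*K_F\sim_\Q0$. Then
$\vol(K_F+tA_F)\leq t^{\dim F}\vol(p_*A_F)$ for $A_F$ ample. By (2), the family is
isotrivial on $F$. Hence $\Var(f)\leq\dim Y-\dim F=\kappa(Y)$, and (3) is proved.

\section{Proof of Proposition~\ref*{prop:A}}\label{sec:A}

\subsection{Curvature estimates}

For tangent vectors $\xi,\eta$ at $z\in Z^\circ$, let $|R|(\xi,\eta)$ be the
maximum of $|\Theta(\xi^\#,\eta^\#)|$ over the points of $X'$ above $z$. For a
$C^1$ map $c$ from a surface to $Z^\circ$, let $\cR(c)$ be the integral of
$c^*|R|$.

\begin{claim}\label{claim:tame}
  In a globally subanalytic family of $C^1$ maps from bounded open subsets of
  $\R^2$ to $Z^\circ$, the numbers $\cR(c)$ are uniformly bounded.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:tame}]
  We use definable choice, generic differentiability and uniform finiteness for
  globally subanalytic sets \cite{vdDM96}. Choose a point $\tilde c(p)\in X'$ above
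  $c(p)$ at which the maximum is attained, subanalytically in $p$ and in the
  parameter. Off a set of dimension at most one, $\tilde c$ is $C^1$, and the
  horizontal lift of $\partial_ic$ is the orthogonal projection of
  $\partial_i\tilde c$. Since $\Theta$ is K\"ahler, it follows that
  $|R|(\partial_1c,\partial_2c)\leq|\partial_1\tilde c\wedge\partial_2\tilde c|_\Theta$.
  So $\cR(c)$ is at most a constant times the area, counted with multiplicity, of a
  subanalytic map to the compact set $\PP^M\times Z$. That area is uniformly bounded
  by the Cauchy--Crofton formula.
\end{proof}

Let $\widetilde Z$ be a smooth projective compactification of $Z^\circ$ with
simple normal crossing boundary. Fix a Hermitian norm $|\cdot|_{\log}$ on its
logarithmic tangent bundle. Near a boundary point, each $\phi'_i$ is a monomial
times a unit on a Kummer cover. Claim~\ref{claim:setup}(3) thus gives
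\begin{equation}\label{eq:R}
  |R|(\xi,\eta)\leq C\,|\xi|_{\log}\,|\eta|_{\log}.
\end{equation}
Choose the $\phi_i$ of Proposition~\ref{prop:A} to be finitely many local
coordinates on $\widetilde Z$ such that $|\cdot|_{\log}\leq C\sum|d\log\phi_i|$.

\begin{rem}\label{rem:length}
  We will prove Proposition~\ref{prop:A} with $L$ replaced by the length
  $L_{\log}\leq CL$ taken with respect to $|\cdot|_{\log}$.
\end{rem}

\begin{claim}\label{claim:retract}
  There is a compact set $K\subset Z^\circ$ with the following property. Let
  $\gamma_0$ be a smooth loop in $Z^\circ$, and put $\ell=L_{\log}(\gamma_0)+1$.
  Then a smooth homotopy in $Z^\circ$ with $\cR\leq C\ell$ joins $\gamma_0$ to a
  loop in $K$ of length at most $C\ell$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:retract}]
  Cover $\widetilde Z$ by finitely many semialgebraic holomorphic charts adapted to
  the boundary. Cut $\gamma_0$ into at most $C\ell$ arcs of small logarithmic length.
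  Each arc lies in a convex box of a chart on which $|\cdot|_{\log}$ is uniformly
  comparable to a constant metric. By \eqref{eq:R}, the linear homotopy from the arc
  to the straight segment with the same ends has $\cR\leq C$.

  Next, there is a semialgebraic $C^1$ homotopy from the identity of $Z^\circ$ to a
  map with relatively compact image. To get one, compose the maps
  $t_i\mapsto t_i+\tau\eps\chi\,t_i/|t_i|$, $0\leq\tau\leq1$, for all charts and all
  boundary coordinates $t_i$. Here $\eps$ is small, and the $\chi$ are semialgebraic
  $C^1$ cutoff functions that equal one on the members of a smaller cover. Apply this
  homotopy to the segments, which form a semialgebraic family. Each contributes a
  bounded amount to $\cR$, by Claim~\ref{claim:tame}, and a bounded amount to the
  final length, by the Cauchy--Crofton formula. Finally, smooth the result.
\end{proof}

\subsection{A holomorphic section}

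Let $g$ be admissible, and put $\ell=L_{\log}(g|_{\partial\Delta})+1$. Attach to
$\overline\Delta$ an annulus $Q$ that carries the homotopy of
Claim~\ref{claim:retract}, and then a half-infinite cylinder that maps to the
final loop $\gamma\subset K$. Call the resulting plane $\Sigma$, and give it a
complex structure that is standard on $\Delta$ and on the cylinder. The lift to
$U$ extends to $\Sigma\setminus S$. Let $P\to\Sigma\setminus S$ be the pull-back of
$X$. Its vertical canonical bundle has a unitary connection with curvature
$\Theta$, and the holonomy of $P$ along every loop is Hamiltonian.

By Claim~\ref{claim:setup}(1), $P$ is locally pulled back from $X'$. In
particular, it is a holomorphic family over $\Delta\setminus S$. Near a point of
$S$, after a base change $z=w^e$, it extends to a stable family $\mathcal S$ pulled
back from $\overline X'$. The Galois action extends to $\mathcal S$. By resolving the
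quotients we complete $P$ to a manifold $\overline P$, proper over $\Sigma$ and
holomorphic over $\Delta$.

Let $J$ be the almost complex structure on $\overline P$ that is integrable over
$\Delta$, and that elsewhere preserves the horizontal distribution and is the given
complex structure on the fibres. Perturb the unitary connection by a small
$1$-form that vanishes on vertical vectors and over $\Delta$, and is translation
invariant on the cylinder. This changes $\Theta$ and $J$ by a small Hamiltonian
perturbation. For a generic choice, the holonomy along $\gamma$ has nondegenerate
fixed points, and all $J$-holomorphic sections of $\overline P$ of finite energy
are regular; see \cite[Ch.~8]{MS12} and \cite{Sch95}. Note that a section meets only
points where $\overline P\to\Sigma$ is a submersion.

For a $J$-holomorphic section $\sigma$, the form $\sigma^*\Theta$ is the sum of the
nonnegative vertical energy density and a curvature term. The curvature term
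vanishes on the cylinder. Its absolute value has integral at most $C\ell$ over $Q$,
and finite integral over $\Delta\setminus S$ by Claim~\ref{claim:tame}.

\begin{claim}\label{claim:section}
  There is a $J$-holomorphic section of $\overline P\to\Sigma$ of finite energy.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:section}]
  We use the following consequence of the invertibility of the Seidel element
  \cite{Sei97,McD00,AMS21}. Every Hamiltonian fibration over $S^2$ with compact
  fibre has a section class with a nonzero genus zero Gromov--Witten invariant.

  Over a circle with Hamiltonian holonomy, the fibration and the closed form $\Theta$
  extend across a disc. Fix such a cap for $\gamma$, and one for the circle of a small
  radius $\eps_0$ around each point of $S$. For $\eps<\eps_0$, cut the cylinder at
  length $1/\eps$ and insert its cap. Around each point of $S$, remove the disc of
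  radius $\eps$. Insert instead the annulus $\eps\leq|z|\leq\eps_0$, traversed
  backwards, followed by the fixed cap. Extend $J$ to a fibred almost complex
  structure on the result.

  We obtain a connected family of Hamiltonian fibrations over $S^2$, in which the
  class of $\Theta$ is constant and the total absolute curvature is bounded. So one
  fixed section class contains a $J$-holomorphic stable curve for every $\eps$. The
  components lying in fibres have positive $\Theta$-area. The section component thus
  has vertical energy bounded independently of $\eps$. As $\eps\to0$, Gromov
  compactness gives a section $\sigma$ over $\Sigma\setminus S$ of finite energy.

  Near a point of $S$, the integral of $\sigma^*\Theta$ is finite. After the base
  change $z=w^e$, the map $q\circ\sigma$ to $\PP^M$ therefore has finite area, and
  extends across the puncture. Since $q$ embeds $\mathcal S$ over the punctured disc,
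  $\sigma$ is a meromorphic section. Hence it extends to $\overline P$.
\end{proof}

\subsection{The index inequality}

Let $\sigma$ be such a section, and let $V$ be the pull-back by $\sigma$ of the
vertical tangent bundle, of rank $n$. On the cylinder, $\sigma$ converges to a
horizontal loop over $\gamma$. Since $\sigma$ is regular, its Fredholm index is
nonnegative \cite{Sch95}:
\begin{equation}\label{eq:index}
  n+2c_1(V)+\mu_{\mathrm{CZ}}\geq0 .
\end{equation}
Here the relative Chern number and the Conley--Zehnder index refer to a unitary
trivialization along the limiting loop. The sign convention for $\mu_{\mathrm{CZ}}$
will not matter.

Rescale the Hermitian metric $\Theta$ on the vertical tangent bundle of $X'$
conformally, so that its determinant is dual to our metric on $\omega_{X'/Z'}$.
Choose the trivialization to be parallel for its Chern connection, corrected by a
path of bounded length in $U(n)$. Over the compact set $K$, the linearized
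symplectic parallel transport differs from this connection by a bounded tensor. As
$\gamma$ has length at most $C\ell$, we get $|\mu_{\mathrm{CZ}}|\leq C\ell$. The
Chern--Weil formula gives
\begin{equation}\label{eq:CW}
  -c_1(V)=\int_{\Sigma\setminus S}\sigma^*\Theta+\sum_{p\in S}\nu_p+O(1),
\end{equation}
where $\nu_p$ is the point mass at $p$ of the curvature current of $\det V^*$.

We check that $\nu_p\geq0$. Near $\sigma(p)$, the map $\overline P\to\Sigma$ is
smooth. Its base change by $z=w^e$ is therefore a manifold, bimeromorphic to
$\mathcal S$ near the section. The pair $(\mathcal S,\mathcal S_0)$ is log canonical
and the other fibres are smooth, so $\mathcal S$ has canonical singularities. The
$q_i$ are thus regular near the section. In a local frame of $\det V^*$, the weight
of the metric is $\frac1m\log\sum|q_i|^2$ plus a smooth function, and this has a
nonnegative point mass.

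Now \eqref{eq:index} and \eqref{eq:CW} give $\int\sigma^*\Theta\leq C\ell$. Over
$\Delta$ we have $\sigma^*\Theta\geq\frac1m g^*\omega_Z$, and the integral over
$\Sigma\setminus\Delta$ is at least $-C\ell$. Hence
\[
  \int_\Delta g^*\omega_Z\leq C\bigl(L_{\log}(g|_{\partial\Delta})+1\bigr),
\]
with $C$ independent of $g$. The discs $g(z^k)$ are admissible as well. Applying the
inequality to them and letting $k\to\infty$ removes the additive constant. \qed

\section{Proof of Proposition~\ref*{prop:B}}\label{sec:B}

\subsection{Choice of metrics}

We may assume that $A$ is very ample. Embed $Y$ by $A$, and let $\omega$ be the
Fubini--Study form. Let $\theta\in c_1(K_Y)$ be the curvature of the metric defined by
$\omega^d$. We identify real $(1,1)$-forms with Hermitian forms so that
$dd^c\psi(\xi,\xi)=\xi\bar\xi\psi$ in local coordinates. Choose $\varphi\leq0$ with
$\theta+dd^c\varphi\geq0$.

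Fix $\delta>0$ such that $e^{\delta\lambda}\in L^2$. For $0<t\leq1$ there is a closed
positive current
\[
  \omega_t=\pi^*\omega_Z+t\omega+dd^c\psi_t,\qquad\sup\psi_t=0,\qquad
  \omega_t^d=c_t\,e^{\delta\lambda}\omega^d ,
\]
with continuous potential, which is a K\"ahler form on $\{s\neq0\}$; see \cite{Kol98}
and \cite[Appendix~B]{BBEGZ19}. Integration shows that $c_t\geq t^{d-v}/C$. The
$\psi_t$ are bounded in $L^1$. So for a suitable $C$, the compact sets
\[
  B_t=\{\lambda\leq C,\ \varphi+\psi_t\geq-C\}
\]
satisfy $\int_{B_t}\omega^d\geq\frac12$.

\begin{claim}\label{claim:metric}
  For each $t$ there are a point $y_0\in B_t$ and a smooth Hermitian metric $h$ on
  $Y$, with $h^d=e^u\omega^d$, such that the form $\beta=\theta+dd^cu+t\omega$
  satisfies
  \[
    \tr_h\beta\leq d\qquad\text{and}\qquad e^{u(y_0)}\leq C\vol(K_Y+tA).
  \]
  The constant is independent of $t$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:metric}]
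  Put $\alpha=\theta+t\omega$ and $\eps=4\vol(K_Y+tA)^{1/d}$. Consider smooth Hermitian
  forms $\gamma$ on the cotangent bundle, with determinants taken in $\omega$-unitary
  frames. Call $\gamma$ \emph{Gauduchon} if
  $\int\langle\gamma,dd^c\psi\rangle\,\omega^d=0$ for all smooth $\psi$. The dual of
  $\omega$ is an example. The functional
  $V(\gamma)=d\int_{B_t}(\det\gamma)^{1/d}\omega^d$ is concave and homogeneous on the
  cone of positive forms.

  Suppose that $\int\langle\gamma,\alpha\rangle\,\omega^d\geq\eps V(\gamma)$ for all
  positive Gauduchon forms. By the Hahn--Banach theorem, the left side extends from the
  space of Gauduchon forms to a linear functional that dominates $\eps V$ on the whole
  cone. This functional is a positive current $\mathcal T=\alpha+dd^c\psi$. Localizing
  $\gamma$ shows that $\mathcal T_{\mathrm{ac}}^d\geq\eps^d\omega^d$ almost everywhere on
  $B_t$. This contradicts Boucksom's inequality
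  $\vol(K_Y+tA)\geq\int\mathcal T_{\mathrm{ac}}^d$ \cite{Bou02}.

  Hence $\int\langle\gamma,\alpha\rangle\,\omega^d<\eps V(\gamma)$ for some positive
  Gauduchon form $\gamma$. Let $0\leq\chi\leq1$ be smooth and equal to one on $B_t$. The
  elliptic operator $u\mapsto\langle\gamma,dd^cu\rangle$ has the constants as its
  cokernel. So we can solve
  \[
    \langle\gamma,\alpha+dd^cu\rangle=d\,\eps'\chi\,(\det\gamma)^{1/d}
  \]
  with a constant $0\leq\eps'<\eps$. Normalize $u$ by $\min_{\supp\chi}u=d\log\eps$. As
  $\supp\chi$ shrinks to $B_t$, the right side stays bounded, so $du$ stays bounded. We
  can therefore arrange that $u(y_0)\leq d\log\eps+1$ at some $y_0\in B_t$. Let $h$ be
  dual to $e^{-u/d}(\det\gamma)^{-1/d}\gamma$. Then
  $\tr_h\beta=d\,\eps'\chi e^{-u/d}\leq d$.
\end{proof}

\subsection{Extremal discs}

Fix $t$, and put $\Gamma=\theta+dd^c\varphi+\omega_t$. For discs centred at $y_0$,
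define $T_\Gamma(r)$ by Jensen's formula. It is nonnegative, increasing and convex in
$\log r$. Write $T=T_\omega$, and let $\E$ denote the mean over $|z|\leq\frac12$ with
respect to Lebesgue measure. Radial functions such as $T_\Gamma$ are evaluated at
$r=|z|$.

\begin{claim}\label{claim:extremal}
  There are a holomorphic map $g$ from a neighbourhood of $\{|z|\leq\frac12\}$ to $Y$
  with $g(0)=y_0$, a real number $w$ and a continuous function $\Phi\geq0$, such that
  \begin{align}
    \E\,T_\Gamma&\geq e^w-2,\label{eq:e1}\\
    \E\bigl(\Phi\cdot(c_te^{\delta\lambda\circ g})^{1/d}\bigr)&\leq5e^w,\label{eq:e2}\\
    d\,M_r\log\Phi&\geq T_\theta(r)+tT(\tfrac12)-u(y_0)-w+C_d\log r
    \qquad(0<r\leq\tfrac12).\label{eq:e3}
  \end{align}
  The constant $C_d$ depends only on $d$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:extremal}]
  In this proof, all constants except $C_d$ may depend on $t$ and $h$. Let $\cD$ be the
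  set of smooth maps $g\colon\overline\Delta\to Y$ that are holomorphic on $\Delta$ and
  satisfy $g(0)=y_0$. Each has a holomorphic lift $\hat g$ to the punctured affine cone
  over $Y$ with $\|\hat g\|=1$ on $\partial\Delta$. It satisfies
  \[
    -M_r\log\|\hat g\|^2=T(1)-T(r),\qquad\|\hat g(0)\|^2=e^{-T(1)} .
  \]
  Consider the functional
  \[
    F(g)=\E\,T_\Gamma-\exp T_\beta(1).
  \]
  We have $T_\Gamma(1)\leq CT(1)+C$ and, since $K_Y$ is pseudoeffective,
  $T_\beta(1)\geq tT(1)-C$. So $F$ is bounded above, and $T(1)$ is bounded on
  $\{F\geq-2\}$. The constant disc has $F=-1$. Choose $\Lambda\geq1$ such that, on
  $\{F\geq-2\}$ and for all $r$,
  \begin{equation}\label{eq:Lambda}
    \bigl|e^{T_\beta(1)}-e^{T_\beta(r)}\bigr|\leq(\Lambda-1)\bigl(T(1)-T(r)\bigr).
  \end{equation}
  Let $\kappa>0$ be a small number, to be fixed in Step~5. Steps 1 to 3 perturb $F$ so
  that a maximizing sequence converges strongly. Steps 4 and 5 compute the second
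  variation.

  \emph{Step 1: localization.} Choose $\rho\in(1-\kappa,1)$ such that
  \[
    F_1=F-\Lambda\bigl(T(1)-T(\rho)\bigr)
  \]
  has $\sup F_1>\sup F-\kappa$. Let $l_0,l_1$ be linear forms that do not vanish at
  $y_0$, and let
  \[
    N(r)=M_r\log|l_0(\hat g)\,l_1(\hat g)|^2-\log|l_0(\hat g(0))\,l_1(\hat g(0))|^2
  \]
  be the counting function of their zeros. It satisfies $0\leq N\leq2T(1)+C$. For
  $c\in C[0,1]$ put $F_2=F_1+\int_0^1cN\,dr$. The function $c\mapsto\sup F_2$ is finite,
  convex and continuous. By Mazur's theorem it is G\^ateaux differentiable on a dense
  set. Fix a positive function $c$ in this set, so small that every disc with
  $F_2>\sup F_2-\kappa$ satisfies
  \begin{equation}\label{eq:tail}
    F\geq-2\qquad\text{and}\qquad T(1)-T(\rho)\leq3\kappa .
  \end{equation}
  Differentiability implies that the functions $N$ have the same weak limit along all
  maximizing sequences of $F_2$. They are bounded, convex and piecewise linear in
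  $\log r$, with integer slopes. So the limit has a discrete set of corners in $(0,1)$.
  Choose $\rho'\in(\rho,1)$ outside this set. By the theorems of Montel and Hurwitz,
  there is $0<\kappa'\leq\kappa$ such that $|l_0(\hat g)|$ and $|l_1(\hat g)|$ are
  uniformly bounded below on $|z|=\rho'$ for all discs with $F_2>\sup F_2-\kappa'$.

  \emph{Step 2: no bubbles inside.} Fix one disc $g_0$ with $F_2(g_0)>\sup F_2-\kappa'$.
  Choose $l_2$ so close to $l_1$ that it has the same properties, and such that $l_0$ and
  $l_2$ have no common zero along $g_0$ in $|z|\leq\rho'$. Let $\cD'\subset\cD$ consist
  of the discs along which $l_0l_2$ has no zero on $|z|=\rho'$. On $\cD'$ put
  \[
    \Res(g)=\prod_{a,b}\frac{z_a-z'_b}2,\qquad F_3=F_2+\eta\log|\Res| .
  \]
  Here $z_a$ and $z'_b$ run over the zeros of $l_0(\hat g)$ and $l_2(\hat g)$ in
  $|z|<\rho'$, with multiplicities. The number $\eta>0$ is so small that
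  $F_3(g_0)>\sup F_2-\kappa'$.

  Let $g_k$ be a maximizing sequence for $F_3$ on $\cD'$. Since $|\Res|\leq1$, we may
  assume that $F_2(g_k)>\sup F_2-\kappa'$ and that $|\Res(g_k)|$ is bounded below. Pass to
  a subsequence such that $T_\beta(1;g_k)\to w$ and $\hat g_k\to\hat g$ locally uniformly.
  A zero of $\hat g$ in $|z|<\rho'$ would force some $z_a$ and $z'_b$ to collide, by
  Hurwitz's theorem. So $\hat g$ has no zero in $|z|\leq\rho'$, and it defines a map $g$
  to $Y$ there. Inequality \eqref{eq:e1} follows from \eqref{eq:tail} and upper
  semicontinuity.

  \emph{Step 3: no loss at the boundary.} For $\varrho$ close to one, the discs
  $g_k(\varrho z)$ lie in $\cD'$, and $|\Res|$ does not decrease under this dilation. The
  terms $\E\,T_\Gamma$, $T(\rho)$ and $\int cN$ change by $o(1)$ as $\varrho\to1$,
  uniformly in $k$. By \eqref{eq:Lambda},
  \[
    F_3\bigl(g_k(\varrho\,\cdot)\bigr)\geq F_3(g_k)+T(1;g_k)-T(\varrho;g_k)-o(1).
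  \]
  As $g_k$ is maximizing, it follows that $M_\varrho\log\|\hat g\|\to0$ for
  $\varrho\to1$. So $\hat g$ has norm one in the Hardy space $H^2$, and
  $\hat g_k\to\hat g$ in $H^2$.

  \emph{Step 4: variations of uniform size.} Fix a large integer $\mu$, depending only on
  $(Y,A)$. For every monomial $x^I$ of degree $2\mu$ we can write
  \[
    x^I\cdot\mathrm{id}_{T_Y}=\sum_jV_j\otimes\zeta_{Ij},
  \]
  where $\zeta_{Ij}\in H^0(\Omega^1_Y(\mu A))$ and the $V_j\in H^0(T_Y(\mu A))$ are induced
  by homogeneous polynomial vector fields tangent to the cone.

  By Beurling's theorem, the polynomial multiples of the functions $\hat g^I$ span a dense
  subspace of $\vartheta H^2$, for an inner function $\vartheta$ with $\vartheta(0)\geq0$.
  We have $|\vartheta|\geq\|\hat g\|^{2\mu}$, and $\vartheta$ has no zero in
  $|z|\leq\rho$. So \eqref{eq:tail} gives
  $\log\vartheta(0)=M_\rho\log|\vartheta|\geq-3\mu\kappa$, whence
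  $\|\vartheta-1\|^2_{H^2}\leq6\mu\kappa$. By Step~3 there are fixed polynomials $c_I(z)$
  such that, for large $k$,
  \[
    b_k=\sum_Ic_I\,\hat g_k^I\qquad\text{satisfies}\qquad\|b_k-1\|_{H^2}^2\leq7\mu\kappa .
  \]

  The bundle $g_k^*T_Y$ has a holomorphic frame $e_1,\dots,e_d$ that is smooth up to the
  boundary and $h$-unitary on $\partial\Delta$. This is the Wiener--Masani factorization,
  cf.\ \cite[Thm.~8.1.1]{PS86}. Let $p$ be a polynomial of degree at most $d$ with
  $\max_{\partial\Delta}|p|=1$, and put $\xi_i=z\,p\,b_k\,e_i$. Then
  \[
    \xi_i=\sum_ja_j\,V_j(\hat g_k),\qquad
    a_j=z\,p\sum_Ic_I\cdot\zeta_{Ij}(\hat g_k)(e_i).
  \]
  The holomorphic functions $a_j$ vanish at $0$. By the maximum principle they are bounded
  independently of $k$. The flow
  $\partial_\tau\hat g_\tau=\sum a_j(z)V_j(\hat g_\tau)$ starting at $\hat g_k$ therefore
  defines a holomorphic family $g_\tau\in\cD'$ with initial velocity $\xi_i$. It exists on
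  a disc $|\tau|\leq\tau_0$ that is independent of $k$. The $\tau$-derivatives of $g_\tau$,
  and the numbers $T(1;g_\tau)$, are bounded uniformly.

  The derivative $\partial_\tau T_\beta(1;g_\tau)$ at $\tau=0$ is complex linear in $p$. So
  we can choose $p=p_k$ such that it vanishes for all $i=1,\dots,d$.

  \emph{Step 5: the second variation.} For a smooth closed $(1,1)$-form $\alpha$, Jensen's
  formula applied to a potential of its pull-back to $(z,\tau)$-space gives
  \[
    \partial_\tau\partial_{\bar\tau}T_\alpha(r;g_\tau)
    =M_r\,\alpha(\partial_\tau g_\tau,\partial_\tau g_\tau).
  \]
  For $\Gamma$ we have the corresponding lower bound in terms of $\chi\omega_t$, where
  $0\leq\chi\leq1$ is any continuous function with compact support in $\{s\neq0\}$. The
  terms $\int cN$ and $\log|\Res|$ are subharmonic in $\tau$. We thus get a lower bound for
  $\partial_\tau\partial_{\bar\tau}F_3(g_\tau)$. By Step~4 it is continuous in $\tau$,
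  uniformly in $k$. For the terms involving $T_\beta$ and $|\partial_\tau T_\beta|^2$, this
  follows from interior estimates for the Laplacian. If the bound at $\tau=0$ were at least
  a fixed positive number along a subsequence, then the mean of $F_3$ over a fixed small
  circle of parameters would exceed $\sup F_3$. Summing over $i$, we conclude that
  \begin{equation}\label{eq:second}
    \E\sum_i\chi\omega_t(\xi_i,\xi_i)\leq e^w\,M_1\bigl(|p_kb_k|^2\tr_h\beta\bigr)
    +\Lambda\,(M_1-M_\rho)\sum_i|\xi_i|^2_\omega+o(1)
  \end{equation}
  as $k\to\infty$. For small $\kappa$, the first term on the right is at most $4de^w$.

  To estimate the second term, let $\epsilon$ be a constant linear combination, of norm one,
  of the frame dual to the $e_i$. The curvature of $h$ is bounded, so
  $\log|\epsilon|_h+C\log\|\hat g_k\|$ is subharmonic. It vanishes on $\partial\Delta$, and
  hence is nonpositive. Consequently
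  \[
    \sum_i|e_i|^2_\omega\geq\|\hat g_k\|^{2C}\,(\tr_h\omega)\circ g_k,
  \]
  with equality on $\partial\Delta$. The right side is a continuous function of $\hat g_k$
  on the closed unit ball of the cone. Moreover, \eqref{eq:tail} gives
  \[
    \|\hat g_k-\hat g_k(\rho\,\cdot)\|^2_{H^2}\leq1-M_\rho\|\hat g_k\|^2\leq3\kappa .
  \]
  We also have $1-\rho<\kappa$ and $\|b_k-1\|^2_{H^2}\leq7\mu\kappa$. So the second term in
  \eqref{eq:second} is bounded above by a quantity that depends only on $\kappa$, $\Lambda$
  and $h$, and tends to zero with $\kappa$. Since $w\geq-C$ independently of $\kappa$, we
  can fix $\kappa$ so that this quantity is at most $e^w$ and $|b_k(0)|\geq\frac12$.

  Put $\Phi_k=|z\,p_kb_k|^2\,|e_1\wedge\dots\wedge e_d|_\omega^{2/d}$. The function
  $\log|e_1\wedge\dots\wedge e_d|^2_h$ vanishes on $\partial\Delta$, and its $dd^c$ is
  $g_k^*(\beta-t\omega)$. It is bounded by $C\,\bigl|\log\|\hat g_k\|\bigr|$. Hence a
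  subsequence of the $\Phi_k$ converges uniformly on $|z|\leq\frac12$ to a function $\Phi$.
  Apply the inequality of arithmetic and geometric means in \eqref{eq:second}, let
  $k\to\infty$, and then let $\chi$ increase to one. This gives \eqref{eq:e2}. Finally,
  Jensen's formula gives
  \[
    M_r\log|e_1\wedge\dots\wedge e_d|_\omega^2=T_\theta(r)-u(y_0)-T_\beta(1)+tT(1)
  \]
  for $g_k$, as well as $M_r\log|b_k|\geq-\log2$ and $M_r\log|p_k|\geq d\log r-C_d$. This
  proves \eqref{eq:e3}.
\end{proof}

\subsection{End of proof}

Constants are now independent of $t$ again. By \eqref{eq:small} and
Claim~\ref{claim:metric}, there is a sequence $t\to0$ along which
$G_t=\log c_t-u(y_0)$ tends to $+\infty$.

Let $\nu$ be a rotation invariant probability measure on $|z|\leq\frac12$ whose density
with respect to $\E$ is at most $D$. Concavity of the logarithm, \eqref{eq:e2} and
\eqref{eq:e3} give
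\begin{equation}\label{eq:final}
  G_t+\int(\delta\,\lambda\circ g+T_\theta)\,d\nu+tT(\tfrac12)
  \leq(d+1)\,w+d\log(5D)+C_d\int\log\frac1{|z|}\,d\nu .
\end{equation}
Recall that $\lambda\geq0$, and note that $T_\theta\geq\varphi(y_0)\geq-C$.

First take $\nu=\E$. We find that $w\to\infty$ and that
$\E\,T_\theta+tT(\frac12)\leq(d+1)w+C$. Put $E=\E\,T_{\pi^*\omega_Z}$. The potentials
$\varphi$ and $\psi_t$ are nonpositive and $y_0\in B_t$. So \eqref{eq:e1} gives
\[
  e^w-2\leq E+\E\,T_\theta+tT(\tfrac12)+C\leq E+(d+1)w+C .
\]
Hence $E\to\infty$ and $w\leq\log E+C$.

Now take for $\nu$ the uniform measure on the cylinder $x_1\leq-\log|2z|\leq x_2$, for
which $D=e^{2x_2}/(x_2-x_1)$ is allowed. Then \eqref{eq:final} bounds the mean of
$\lambda\circ g$ as required. The discs $z\mapsto g(z/2)$ have all the asserted
properties. \qed

\section{Families with finite monodromy}

The symplectic monodromy is compatible with base change. Applying
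Theorem~\ref{thm:main}(1) to the cover on which it becomes trivial, we obtain the
following partial form of topological hyperbolicity in the sense of \cite{LSZ21}.

\begin{thm}\label{thm:finite}
  Let $f\colon X\to U$ be a smooth family of canonically polarized manifolds with
  quasi-finite moduli map. Let $V$ be a resolution of an irreducible subvariety of $U$. If
  the image of $\pi_1(V)\to\pi_1(U)$ is finite, then the corresponding finite \'etale cover
  of $V$ is birational to a projective variety of general type. In particular, the image is
  nontrivial unless $V$ itself is birational to a projective variety of general type. \qed
\end{thm}

\end{document}
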